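\documentclass{amsart}

\usepackage{amssymb,amsmath,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
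\def\QED{\hfill $\Box$\medskip}

\begin{document}

\title[Maps between congruence ball quotients]{Holomorphic maps between non-compact congruence ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Siu asked whether a holomorphic embedding between complex ball quotients must be totally geodesic, and whether a ball quotient can map onto one of smaller dimension. We answer both questions, in all dimensions, for non-compact congruence quotients when the level of the target is not a prime power. Every holomorphic map between such quotients whose image is not relatively compact is a totally geodesic isometric immersion. This holds even if the source is a curve. We deduce it from a rigidity property of abelian schemes over congruence modular curves: an abelian scheme with such a level structure is isogenous to the product of a power of the universal elliptic curve and an abelian scheme with good reduction at every cusp. Examples show that neither the congruence hypothesis nor the hypothesis on the level can be removed.
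\end{abstract}

\maketitle

\section{Introduction}

Let $\B^n$ be the complex unit ball, and let $X=\Gamma\backslash\B^n$ and $X'=\Gamma'\backslash\B^m$ be quotients by torsion-free lattices. Holomorphic maps between irreducible locally symmetric varieties of higher rank are controlled by superrigidity, but lattices in $U(n,1)$ need not be superrigid. In 1984 Siu \cite{Siu} raised two problems. Is every holomorphic embedding $X\to X'$ with $n\ge2$ totally geodesic? Can there be a surjective holomorphic map $X\to X'$ with $n>m\ge2$? He stated them for compact quotients, and they have since been studied for quotients of finite volume as well.

Cao and Mok \cite{CM} proved that a holomorphic immersion of compact quotients is totally geodesic if $m<2n$, and To \cite{To} extended this to proper immersions in finite volume. For $m\ge 2n$, the results that we know of assume something more about the map. Mok \cite{Mok} assumes that the tangent sequence splits, and Du \cite{Du} imposes a splitting condition on the normal bundle. Baldi, Miller, Stover and Ullmo \cite{BMSU} treat arithmetic quotients, and assume that infinitely many totally geodesic divisors have totally geodesic preimage. On the second problem, Koziarz and Mok \cite{KM} showed that a map with $n>m\geq 2$ cannot be a submersion. Maps that are not totally geodesic do exist, for instance from some compact ball quotients onto curves \cite{Toledo,Deraux}.

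Here we solve both problems for non-compact congruence quotients with a mild level structure on the target. Suppose that $\Gamma$ is a non-uniform congruence lattice, and that $\Gamma'$ has finite index in a non-uniform principal congruence group whose level is not a prime power; level $6$ is enough. We prove in Theorem \ref{balls} that \emph{every holomorphic map $X\to X'$ whose image is not relatively compact is a totally geodesic isometric immersion}. In particular, all proper holomorphic maps are totally geodesic, and there is no dominant one if $n>m$. There is no condition on $n$, on $m$ or on the differential of the map, and the case $n=1$ is included. The method needs a cusp, so it says nothing about Siu's original compact case.

The proof goes through the modular curves contained in $X$. An abelian scheme over a modular curve has, at each cusp, a limit period point. Its N\'eron--Tate height is minus a sum of local terms, one for each place of a number field. The $q$-expansions of modular functions converge on the open unit disc at every place, and we show that this makes every local term non-negative. Hence all of them vanish, and the vanishing at a complex place is a case of equality in the Schwarz lemma. The same argument shows that the universal elliptic curve accounts for all the degeneration of such an abelian scheme (Theorem \ref{schemes}).

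Sections \ref{sec2} and \ref{sec3} collect the facts that we need about ball quotients and about degenerating abelian varieties. Section \ref{sec4} contains the local inequalities and the two main theorems. Section \ref{sec5} gives examples showing that the hypotheses are needed.

{\it Remark:}
Several ingredients have precedents. Playing integral power series against the Schwarz lemma is the principle behind arithmetic algebraization theorems, such as those of \cite{BC,CDT}. A relation between limit periods and N\'eron--Tate heights is proved for nodal curves by Bloch, de Jong and Sert\"oz \cite{BdJS}. The constancy of the reduction type over a $p$-adic disc, which is Step 2 of Lemma \ref{finite}, is an idea that we take from Oswal, Shankar and Zhu \cite[\S3]{OSZ}. The last step of Theorem \ref{schemes} resembles the way in which Viehweg and Zuo \cite{VZ} split a family that is assumed to attain the Arakelov bound.

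{\it Notation:}
We write $\HH$ for the upper half-plane. For $N\ge3$ we put $Y(N)=\Gamma(N)\backslash\HH$ and $q=e^{2\pi iz/N}$. We denote by $X(N)$ the compactification of $Y(N)$, and by $\cE\to Y(N)$ the universal elliptic curve. All balls carry the invariant metric of one fixed holomorphic sectional curvature. If $v$ is a place of a number field $k$, then $|\cdot|_v$ extends the usual absolute value of $\Q_v$, and $d_v=[k_v:\Q_v]$.

\section{Ball quotients and modular curves}\label{sec2}

Let $K\subset\C$ be an imaginary quadratic field. Let $V$ be a $K$-vector space with a hermitian form $(\ ,\ )$ of signature $(n,1)$, $n\ge1$, which has a non-zero isotropic vector. The ball $\B_V\cong\B^n$ is the set of negative lines in $V_\C=V\otimes_K\C$. For an $\cO_K$-lattice $L\subset V$, let $\Gamma_L(M)$ be the group of isometries of $L$ that act trivially on $L/ML$.

\begin{definition}
A subgroup $\Gamma\subset U(V)$ is {\it arithmetic} if it is commensurable with $\Gamma_L(1)$. It is a {\it congruence} subgroup if, in addition, it contains some $\Gamma_L(M)$. When $\Gamma$ is torsion-free, we call $\Gamma\backslash\B_V$ a {\it non-compact arithmetic} (resp.\ {\it congruence}) {\it ball quotient}.
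\end{definition}

Up to commensurability, all non-uniform arithmetic lattices acting on $\B^n$ arise in this way. For $n=1$ we recover the modular curves.

\begin{definition}
A group of automorphisms of a free $\Z$-module $\Lambda$ of finite rank is {\it admissible} if, for two distinct primes $\ell$, its closure in $\GL(\Lambda\otimes\Z_\ell)$ is a pro-$\ell$ group.
\end{definition}

This means that the group is unipotent modulo each of the two primes, and it depends only on $\Lambda\otimes\Q$. If $M>1$ is not a prime power, then $\Gamma_L(M)$ and $\Gamma_1(M)\subset\SL_2(\Z)$ are admissible. A root of unity that is an eigenvalue of an element of an admissible group has $\ell$-power order for both primes, so it equals $1$. Thus an admissible group is torsion-free, and its quasi-unipotent elements are unipotent.

Let $w\in V$ be a non-zero isotropic vector. Choose an isotropic $w^*\in V$ with $(w,w^*)=1$, and let $V_0=\{w,w^*\}^\perp$. Each point of $\B_V$ is spanned by a unique vector $x=w^*+u+\frac{i\tau}{2}w$ with $u\in V_0\otimes_K\C$ and $\tau\in\C$. In the coordinates $(u,\tau)$, the ball is the region where
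\begin{equation}\label{horo}
h_w(x)=-\frac{(x,x)}{|(x,w)|^2}=\im\tau-|u|^2
\end{equation}
is positive. Let $\Gamma$ be a torsion-free arithmetic subgroup. The transvections along $w$ that lie in $\Gamma$ form an infinite cyclic group, with a generator $\gamma_w$ acting by $(u,\tau)\mapsto(u,\tau+t_w)$, where $t_w>0$. The image of $\{h_w=1\}$ in $\Gamma\backslash\B_V$ is compact. The quotient $\Gamma\backslash\B_V$ is the union of a compact set and the images of $\{h_w\ge1\}$ for finitely many $w$.

For $u\in V_0$, the vectors $w$ and $w^*+u$ span a hyperbolic plane over $K$. Its special unitary group is $\SL_2$ over $\Q$, and its ball is the half-plane $\HH_u=\{(u,\tau):\im\tau>|u|^2\}$. We identify $\HH_u$ with $\HH$ compatibly with $\SL_2(\Q)$, so that $w$ corresponds to the cusp $\infty$. Then $h_w$ is a constant multiple of $\im z$ on $\HH_u$. If $\Gamma$ is a congruence subgroup, its intersection with this copy of $\SL_2(\Q)$ contains some $\Gamma(N)$, and we obtain a holomorphic map
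\begin{equation}\label{curve}
j_u:Y(N)\longrightarrow\Gamma\backslash\B_V .
\end{equation}

An arithmetic ball quotient carries a holomorphic family of polarized abelian varieties, with monodromy group $\Gamma$. The fibre at $x$ is $V_\C/L$, for a $\Gamma$-stable lattice $L$, with the complex structure that equals $i$ on $x^\perp$ and $-i$ on $x$. The polarization is a multiple of $\im(\ ,\ )$. Up to a constant factor, the Hodge norm is $\|\xi\|_x^2=(\xi,\xi)-2|(\xi,x)|^2/(x,x)$. For an isotropic vector this gives
\begin{equation}\label{norm}
\|w\|_x^2=2/h_w(x).
\end{equation}
A holomorphic family of polarized abelian varieties over a smooth algebraic variety is an abelian scheme \cite[4.4.3]{Deligne}.

The congruence hypothesis will be used only through the following classical result.

\begin{theorem}\label{qexp}\cite[Theorem 3.52 and \S6.2]{Shimura}
The regular functions on $Y(N)$ with rational $q$-expansion define a model of $Y(N)$ over $\Q$, and their $q$-expansions lie in $\Z[[q]][1/q]\otimes\Q$.
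\end{theorem}

\section{Degenerations of abelian varieties}\label{sec3}

We recall how a degenerating abelian variety is described over $\C$ and over a number field. The general reference is \cite{FC}.

Let $A$ be a polarized abelian scheme of relative dimension $g$ over $Y(N)_\C$. Over $\HH$, its homology is a fixed lattice $\Lambda$ with an alternating form $\psi$, complex structures $J_z$ on $\Lambda_\R$, and Hodge norms $\|\xi\|_z^2=\psi(J_z\xi,\xi)$. Let $T$ be the monodromy of $z\mapsto z+N$, and suppose that it is unipotent. Then $A$ has semistable reduction at $\infty$ and $(T-1)^2=0$. Put
\[
I=(T-1)\Lambda_\R,\qquad r=\dim I .
\]
If the polarization is principal, choose a symplectic basis of $\Lambda$ whose first $r$ vectors span $I$. Then $A_z=\C^g/(\Z^g+\Omega(z)\Z^g)$, the space $I$ is $\R^r\times0$, and
\begin{equation}\label{period}
\Omega(z)=\frac zN\begin{pmatrix}\beta&0\\0&0\end{pmatrix}+\Omega^0(q).
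\end{equation}
Here $\beta$ is a positive definite integral $r\times r$ matrix, and $\Omega^0$ is holomorphic on the whole disc $|q|<1$. The lower right block of $\im\Omega^0(q)$ is positive definite on this disc.

Now let $k$ be a number field, and let $A$ be a principally polarized abelian variety over $k((q))$ with semistable reduction. The identity component $G_0$ of the special fibre is an extension of an abelian variety $B_0$ by a torus $\TT$. We assume that $\TT$ is split, with character group $\Xi$. By \cite[Chapters II and III]{FC}, $A$ is uniformized by an extension $\widetilde G$ of an abelian scheme over $k[[q]]$ by $\TT$, with special fibre $G_0$, and by a period homomorphism $\iota:\Xi\to\widetilde G(k((q)))$. There is a unique way of writing
\[
\iota(x)=q^{\beta(x)}\,\iota'(x),\qquad \beta(x)\in\Hom(\Xi,\Z),\quad \iota'(x)\in\widetilde G(k[[q]]).
\]
Let $\iota_0(x)\in G_0(k)$ be the reduction of $\iota'(x)$, and let $c(x)$ be its image in $B_0(k)$. We use three standard properties of these data.

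\begin{itemize}
\item[(U1)] $B_0$ has a principal polarization $\lambda$. The push-out of $G_0$ along $x\in\Xi$ is the $\mathbb G_m$-torsor of non-zero vectors in the restriction of $\mathcal P^{-1}$ to $B_0\times\{\lambda c(x)\}$, where $\mathcal P$ is the Poincar\'e bundle.
\item[(U2)] A compatible system of $\ell$-power roots of $\iota(x)$ in $\widetilde G$ defines an element of $T_\ell A$, additively and Galois-equivariantly. Its Weil pairing with $\mu\otimes\zeta\in\Hom(\Xi,\Z)\otimes\Z_\ell(1)=T_\ell\TT$ is $\zeta^{\mu(x)}$ \cite[III.7]{FC}. This fixes our sign convention for the Weil pairing.
\item[(U3)] Suppose that $A$ comes from an abelian scheme over $Y(N)_k$, with period matrix \eqref{period} under an embedding $k\to\C$. Then $\Xi=\Z^r$, the group $G_0(\C)$ is the quotient of $\C^g$ by $\Z^g+\Omega^0(0)(0\times\Z^{g-r})$, the torus is $\C^r/\Z^r$, and $\iota_0(x)$ is the class of $\Omega^0(0)(x,0)$. This is the agreement of the algebraic and analytic uniformizations \cite{Lan}.
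\end{itemize}

Let $v$ be a place of $k$. Since $B_0(k_v)$ is compact, there is a unique continuous homomorphism $\nu_v:G_0(k_v)\to\Hom(\Xi,\R)$ such that $\nu_v(t)(x)=-\log|x(t)|_v$ for $t\in\TT(k_v)$. We define the {\it local terms}
\[
\delta_v(x)=\nu_v(\iota_0(x))(x),\qquad x\in\Xi .
\]
At an archimedean place, put $P=\im\Omega^0(0)$ and split it into blocks as in \eqref{period}. By (U3), we have $\nu_v(\zeta_1,\zeta_2)(x)=2\pi\,x^t(\im\zeta_1-P_{12}P_{22}^{-1}\im\zeta_2)$ for $(\zeta_1,\zeta_2)\in\C^r\times\C^{g-r}$. Hence
\begin{equation}\label{schur}
\delta_v(x)=2\pi\,x^t(P_{11}-P_{12}P_{22}^{-1}P_{21})x=2\pi\min_{y\in\R^{g-r}}(x,y)^tP\,(x,y).
\end{equation}

\begin{proposition}\label{height}
For every $x\in\Xi$, almost all the $\delta_v(x)$ vanish, and $\sum_vd_v\,\delta_v(x)\le0$.
\end{proposition}

{\bf Proof:} The function $\exp(-\nu_v(\cdot)(x))$ defines a $v$-adic metric on the line bundle in (U1). It is compatible with the group law, so it is N\'eron's canonical metric. The sum is therefore $[k:\Q]$ times the canonical height of $c(x)$ with respect to that bundle; this is Bloch's description of the height pairing \cite{Bloch,MT}. By (U1), this height is $-\hat h_{\mathcal L}(c(x))$, where $\mathcal L=(1,\lambda)^*\mathcal P$. The bundle $\mathcal L$ is symmetric and ample, so $\hat h_{\mathcal L}\ge0$. \QED

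The sign can also be read from \eqref{schur}. As a function of the point $\Omega^0_{21}(0)x$, the logarithm $-\delta_v(x)$ of the metric is strictly plurisubharmonic, as it must be for the dual of an ample bundle.

Finally, let $Z$ be a normal integral noetherian scheme on which $\ell$ is invertible. Let $G$ be a semi-abelian scheme over $Z$ whose generic fibre is a principally polarized abelian variety, with rational Tate module $V_\ell$. Fix a generator $\varepsilon$ of $\Z_\ell(1)$, so that the Weil pairing $\langle\ ,\ \rangle$ takes values in $\Q_\ell$. Let $\widetilde Z$ be the normalization of $Z$ in an algebraic closure of its function field. For $y\in\widetilde Z$, the $\ell$-power torsion of $G_y$ lifts canonically to the generic fibre. The cocharacters of the maximal torus of $G_y$, evaluated at $\varepsilon$, thus span a $\Q$-subspace $C_y\subset V_\ell$, and $C_y\otimes\Q_\ell\to V_\ell$ is injective.

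\begin{itemize}
\item[(S1)] If $y'$ specializes to $y$, then $C_{y'}\subset C_y$. The toric rank $\dim C_y$ is a constructible function on $Z$ \cite[I.2]{FC}.
\item[(S2)] Let $y$ lie over a point of codimension one, and let $\gamma$ be an element of its inertia group with $\ell$-adic tame character $\varepsilon$. Then $\gamma$ is unipotent on $V_\ell$. The symmetric form $\langle a,(\log\gamma)b\rangle$ is induced, through the map $a\mapsto\langle a,\cdot\rangle|_{C_y}$, by a positive definite $\Q$-valued form on $\Hom(C_y,\Q)$ \cite[IX.10.4]{SGA7}.
\end{itemize}

\section{Rigidity theorems}\label{sec4}

\subsection{Rigidity at a cusp}

Identify the real homology of $\cE$ over $\HH$ with $\R^2$. For an abelian scheme $A$ over $Y(N)_\C$, let $W$ be the space of linear maps $\R^2\to\Lambda_\R$ that commute with the complex structures of $\cE_z$ and $A_z$ for all $z\in\HH$. Let $U\subset\Lambda_\R$ be the sum of their images.

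\begin{proposition}\label{cusp}
Let $A$ be a polarized abelian scheme over $Y(N)_\C$ with admissible monodromy group. Then $T$ is unipotent, and:
\begin{itemize}
\item[(i)] for every $\xi\in I$, the function $\im z\cdot\|\xi\|_z^2$ is constant on $\HH$;
\item[(ii)] $I\subset U$.
\end{itemize}
\end{proposition}

The proof rests on two lemmas, one for each kind of place. The first one does not use admissibility.

\begin{lemma}\label{infinite}
Let $A$ be a principally polarized abelian scheme over $Y(N)_\C$ with $T$ unipotent, and let $\delta$ be the quadratic form on $\R^r$ given by \eqref{schur}. Then $\delta\ge0$. Moreover, $\delta=0$ if and only if assertion {\rm(i)} of Proposition \ref{cusp} holds, and in that case {\rm(ii)} holds too.
\end{lemma}

{\bf Proof of Lemma \ref{infinite}:} Let $\xi=(x,y)\in\R^r\times\R^{g-r}$. The function $\xi^t\im\Omega^0(q)\,\xi$ is harmonic on the unit disc. Since $\im\Omega>0$, it is at least $\frac1{2\pi}x^t\beta x\log|q|$, which tends to $0$ as $|q|\to1$. By the minimum principle, $\im\Omega^0(q)$ is positive semi-definite for all $q$. In particular $\delta\ge0$.

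Suppose that $\delta=0$. Then the kernel of $P$ is the graph $\{(x,Dx)\}$ of a real matrix $D$. For $\xi$ in this kernel, the harmonic function above vanishes at $0$, hence everywhere. By semi-definiteness $\im\Omega^0(q)\,\xi=0$, so $\Omega^0(q)\xi$ is a constant real vector. Therefore
\[
E^t\,\Omega(z)\,E=\begin{pmatrix}z\cdot1_r&0\\0&\Omega^0_{22}(q)\end{pmatrix}+E',\qquad E=\begin{pmatrix}1&0\\D&1\end{pmatrix}\begin{pmatrix}(\beta/N)^{-1/2}&0\\0&1\end{pmatrix},
\]
where $E'$ is a constant real symmetric matrix. The substitution $\Omega\mapsto E^t\Omega E-E'$ comes from a real symplectic change of basis, and the first $r$ vectors of the new basis still span $I$. So $(\Lambda_\R,J_z)$ has $r$ copies of the homology of $\cE_z$ as orthogonal direct summands, independently of $z$. The space $I$ is spanned by the $r$ vectors that correspond to $1\in\R+\R z$. These are orthogonal, and each has squared norm $1/\im z$. This proves (i) and (ii).

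Conversely, let $S(z)$ be the Schur complement of the lower right block of $\im\Omega(z)$. For $\xi=(x,0)\in I$ we have $\|\xi\|_z^2=\xi^t(\im\Omega)^{-1}\xi=x^tS(z)^{-1}x$. If (i) holds, then $S(z)/\im z$ is constant. But $x^tS(z)x=\frac{\im z}{N}x^t\beta x+\frac1{2\pi}\delta(x)+o(1)$ as $\im z\to\infty$. Hence $\delta=0$. \QED

\begin{lemma}\label{finite}
Let $A$ be a principally polarized abelian scheme over $Y(N)_k$ with split semistable reduction at $\infty$. Let $v$ be a finite place of $k$. Suppose that, for some prime $\ell$ with $v\nmid\ell$, the image of $\pi_1(Y(N)_k)$ in $\GL(T_\ell A)$ is a pro-$\ell$ group. Then $\delta_v(x)\ge0$ for all $x\in\Xi$.
\end{lemma}

{\bf Proof of Lemma \ref{finite}:} Let $\cO$ be the ring of integers of $k_v$, with uniformizer $\varpi$ and residue field $\kappa$. Put $R=\cO[[q]]$ and $\mathcal U=\Spec R[1/\varpi q]$. Theorem \ref{qexp} gives a morphism $\mathcal U\to Y(N)_k$, and we pull $A$ back to $\mathcal U$. All algebraic closures are taken inside a fixed algebraic closure of $k_v((q))$.

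{\it Step 1: the monodromy.} The group $\pi_1(\mathcal U)$ acts on $V_\ell$ through a pro-$\ell$ group, and $\varpi,q$ is a regular system of parameters of $R$. By Abhyankar's lemma \cite[XIII.5.3]{SGA1}, the action becomes trivial after adjoining the maximal unramified extension of $\cO$ and all $\ell$-power roots of $\varpi$ and $q$. So it factors through
\[
\mathcal G=\Z_\ell(1)^2\rtimes\widehat\Z .
\]
Let $\phi\in\mathcal G$ be a lift of the Frobenius of $\kappa$. Every $\gamma\in\Z_\ell(1)^2$ is conjugate under $\phi$ to $\gamma^{\#\kappa}$, so its eigenvalues are roots of unity. It follows that $\Z_\ell(1)^2$ acts through a finite group on the semisimplification of $V_\ell$. Let $\gamma_\varpi\in\Z_\ell(1)^2$ be the element that multiplies the roots of $\varpi$ by $\varepsilon$ and fixes those of $q$. Let $\cN$ be the logarithm of its unipotent part on $V_\ell$, and put $Q(a,b)=\langle a,\cN b\rangle$. This form is symmetric.

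{\it Step 2: the toric rank is constant.} Let $R'$ be the normalization of $R$ in the field generated by $A[\ell^2]$. Then $\Spec R'[1/\varpi q]$ maps to a projective toroidal compactification of the Siegel moduli scheme of level $\ell^2$ \cite[IV.6 and V.5]{FC}. Let $Z$ be the normalization of the closure of the graph of this map. It is proper and birational over $\Spec R'$, and $A$ extends to a semi-abelian scheme $G$ over $Z$. The closed fibre $F$ of $Z\to\Spec R$ has dimension at most one. It is connected, because $Z$ is connected and proper over a complete local ring.

Let $y$ be a closed point of $F$. The local ring of $Z$ at $y$ has dimension two, so it has a prime of height one that does not contain $\varpi q$. This gives a finite extension $k'/k_v$ and a morphism $\Spec\cO_{k'}\to Z$, whose closed point goes to $y$ and whose generic point lies over $\mathcal U$. The pull-back of $G$ is the identity component of the N\'eron model of an abelian variety over $k'$. By the Weil bounds, the toric rank of $G_y$ is the number of eigenvalues of a Frobenius element of $k'$ on $V_\ell$ that are roots of unity.

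In $\mathcal G$, such an element has the form $\gamma\phi^f$, with $\gamma\in\Z_\ell(1)^2$ and $f\ge1$. By Step 1, some power of it acts on the semisimplification as the same power of $\phi^f$. So the toric rank of $G_y$ is the number of eigenvalues of $\phi$ that are roots of unity, which does not depend on $y$. By constructibility, the toric rank is the same at all points of $F$, closed or not.

{\it Step 3: positivity.} Let $\eta_0\in\widetilde Z$ be the centre of the $q$-adic valuation, so that $C_0:=C_{\eta_0}=\Hom(\Xi,\Q)$. Choose also a point of $Z$ above the prime $(\varpi)$ of $R$; it has codimension one. This point and the image of $\eta_0$ both specialize to closed points of $F$, and these two closed points are joined by a chain of curves in $F$. By going up and going down, we can lift the whole chain of specializations and generizations to $\widetilde Z$, starting from $\eta_0$. It ends at a point $\eta_1$ above $(\varpi)$.

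By (S1) and Step 2, the spaces $C_y$ at the intermediate points $y$ of the chain are all equal to one $\Q$-vector space $C$, which contains both $C_0$ and $C_{\eta_1}$. An inertia element at $\eta_1$ with tame character $\varepsilon$ maps to a positive integral power of $\gamma_\varpi$, because $\varpi$ vanishes at $\eta_1$ and $q$ does not. By (S2), $Q$ is therefore induced by a positive semi-definite $\Q$-valued form on $\Hom(C,\Q)$.

Regard $x\in\Xi$ as a linear form on $C_0$. By semi-definiteness, it has an extension $\tilde x\in\Hom(C,\Q)$ that is orthogonal to all linear forms vanishing on $C_0$. Choose $a\in V_\ell$ with $\langle a,\cdot\rangle|_C=\tilde x$. Then
\begin{equation}\label{lift}
Q(a,a)\in\Q_{\ge0},\qquad Q(b,a)=0\quad\text{whenever }\langle b,C_0\rangle=0 .
\end{equation}

{\it Step 4: the local term.} The group $G_0(k_v)$ has an open pro-$p$ subgroup, where $p$ is the characteristic of $\kappa$, and the image of this subgroup in $B_0(k_v)$ has finite index. So there is an integer $e\ge1$ with $\iota_0(x)^e=t\,s$, where $t\in\TT(k_v)$ and $s$ lies in that subgroup. Since $\nu_v(s)=0$,
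\[
\delta_v(x)=-\log|\varpi|_v\cdot\ord_\varpi x(t)/e .
\]
We have $\iota(x)^e=q^{e\beta(x)}\,t\,s'$, where $s'\in\widetilde G(k_v[[q]])$ lifts $s$. As $\ell\ne p$, the point $s$ has a compatible system of $\ell$-power roots in $G_0(k_v)$. By Hensel's lemma, $s'$ has one in $\widetilde G(k_v[[q]])$. Multiplying it by roots of $q^{e\beta(x)}t$ and applying (U2), we get an element $ea'\in T_\ell A$, on which the Galois group of $k_v((q))$ acts through the Kummer cocycle of $q^{e\beta(x)}t$. Thus
\[
\langle a',\cdot\rangle|_{C_0}=x,\qquad \cN a'=\ord_\varpi(t)/e\in C_0 .
\]
Put $b=a-a'$. It pairs to zero with $C_0$, so $Q(b,a')=\langle b,\cN a'\rangle=0$. Also $Q(b,a)=0$ by \eqref{lift}. Hence
\[
\ord_\varpi x(t)/e=Q(a',a')=Q(a,a)\ge0,
\]
and $\delta_v(x)\ge0$. \QED

{\bf Proof of Proposition \ref{cusp}:} Local monodromy is quasi-unipotent, so $T$ is unipotent by admissibility. By Zarhin's trick \cite[16.12]{Milne}, the product polarization of $A^8$ descends to a principal polarization of an isogenous abelian scheme. Its monodromy is admissible, and (i) and (ii) for it imply (i) and (ii) for $A$. So we may assume that $A$ is principally polarized.

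Suppose first that $A$ is defined over a number field $k\subset\C$. We enlarge $k$ so that the torus at $\infty$ splits, and so that the arithmetic and geometric monodromy groups agree modulo the two primes given by admissibility. Every finite place of $k$ is prime to one of these two primes, so Lemma \ref{finite} applies to it. For every embedding $k\to\C$, the corresponding conjugate of $A$ is again an abelian scheme over $Y(N)_\C$, with the same parameter $q$, by Theorem \ref{qexp}. So Lemma \ref{infinite} applies at every archimedean place. Thus $\delta_v(x)\ge0$ for all $v$ and all $x$, and Proposition \ref{height} forces $\delta_v(x)=0$. Lemma \ref{infinite} now gives (i) and (ii).

In general, $A$ is the fibre at a complex point $s$ of a principally polarized abelian scheme over $Y(N)\times S$, where $S$ is a smooth variety over $\Qbar$. The fibres at points near $s$ have the same monodromy representation, and their Hodge norms vary continuously. Since $S(\Qbar)$ is dense in $S(\C)$, assertion (i) passes to the limit. Then (ii) follows from Lemma \ref{infinite}. \QED

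\subsection{Abelian schemes over modular curves}

Applying Proposition \ref{cusp} at all the cusps gives a global statement.

\begin{theorem}\label{schemes}
Let $A$ be an abelian scheme over $Y(N)_\C$ whose monodromy group is admissible with respect to two primes dividing $N$. Then $A$ is isogenous to $\cE^r\times B$ for some $r\ge0$, where $B$ extends to an abelian scheme over $X(N)$.
\end{theorem}

The condition that the two primes divide $N$ can always be met by raising the level. So the theorem covers every abelian scheme with constant $M$-torsion over a congruence modular curve, where $M>1$ is not a prime power.

\medskip
{\bf Proof:} Choose a polarization, and let $\rho$ be the monodromy representation. The group $\Gamma(N)$ acts on $W$ by $\varphi\mapsto\rho(\gamma)\varphi\gamma^{-1}$. For $\varphi,\varphi'\in W$, let $\varphi^*$ be the adjoint of $\varphi$ with respect to the alternating forms. Then $\varphi^*\varphi'$ commutes with the complex structures of all the $\cE_z$, so it is a scalar. These scalars define a positive definite invariant form on $W$. The evaluation map $W\otimes\R^2\to U$ pulls $\psi$ back to a non-degenerate form. Hence it is an isomorphism, and $\Lambda_\R=U\oplus U^\perp$. Both summands are stable under $\rho$ and under all the $J_z$.

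For $c\in\PP^1(\Q)$, let $\gamma_c$ generate the stabilizer of $c$ in $\Gamma(N)$, and put $I_c=(\rho(\gamma_c)-1)\Lambda_\R$. Proposition \ref{cusp}, applied to the translates of $A$ by $\SL_2(\Z)$, gives $I_c\subset U$. Therefore $\gamma_c$ acts trivially on $U^\perp$. It also acts trivially on $W$, where it is both unipotent and orthogonal. So $I_c=W\otimes(\gamma_c-1)\R^2$, and $U=I_\infty+I_0$. In particular, $U$ and $U^\perp$ are defined over $\Q$.

Since $\gamma_\infty$ and $\gamma_0$ generate the algebra $M_2(\R)$, the space $W$ consists of all the maps $\R^2\to U$ that commute with these two elements. So $W$ is defined over $\Q$ as well, and $W_\Z=W\cap\Hom(\Z^2,\Lambda)$ is a lattice in it. The group $\Gamma(N)$ preserves $W_\Z$ and a definite form, so it acts on $W$ through a finite group. Its action on $\Hom(\Z^2,\Lambda)$ is admissible, so this finite group is trivial.

A basis of $W_\Z$ now defines a homomorphism $\cE^r\to A$ with finite kernel, whose image has homology $U$. Let $B$ be the abelian subscheme with homology $U^\perp$. Its local monodromy is trivial at every cusp, so it has good reduction there by the criterion of N\'eron--Ogg--Shafarevich. \QED

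\begin{corollary}\label{noncong}
Let $\Gamma\subset\SL_2(\Z)$ be torsion-free of finite index, and let $A$ be an abelian scheme over $\Gamma\backslash\HH$. Suppose that the semistable reductions of $A$ at the cusps do not all have the same toric rank. If $M>1$ is not a prime power, then the kernel of the action of $\Gamma$ on $A[M]$ is not a congruence subgroup.
\end{corollary}

{\bf Proof:} Otherwise the kernel contains some $\Gamma(N)$ with $M\mid N$. By Theorem \ref{schemes}, the toric rank is then equal to $r$ at every cusp. \QED

\subsection{Maps between ball quotients}

We now return to Siu's problems.

\begin{theorem}\label{balls}
Let $X=\Gamma\backslash\B_V$ be a non-compact congruence ball quotient. Let $X'=\Gamma'\backslash\B_{V'}$ be a non-compact arithmetic ball quotient with $\Gamma'$ admissible. Then every holomorphic map $f:X\to X'$ whose image is not relatively compact is a totally geodesic isometric immersion.
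\end{theorem}

The spaces $V$ and $V'$ may be defined over different fields $K$ and $K'$. Let $F:\B_V\to\B_{V'}$ be a lift of $f$, equivariant for a homomorphism $\rho:\Gamma\to\Gamma'$. We first locate a cusp with non-trivial monodromy.

\begin{lemma}\label{escape}
There is a non-zero isotropic vector $w\in V$ with $\rho(\gamma_w)\ne1$.
\end{lemma}

{\bf Proof of Lemma \ref{escape}:} Suppose that $\rho(\gamma_w)=1$. For fixed $u$, the map $F(u,\cdot)$ is then a bounded holomorphic function of $\zeta=\exp(2\pi i(\tau-i|u|^2)/t_w)$ on the punctured unit disc, and it extends to $\zeta=0$. The condition $h_w\ge1$ reads $|\zeta|\le e^{-2\pi/t_w}$. By the Schwarz lemma, the image of this smaller disc has diameter bounded independently of $u$. So the image of $\{h_w\ge1\}$ in $X'$ lies within a bounded distance of the compact image of $\{h_w=1\}$. If this happened for every $w$, then $f(X)$ would be relatively compact. \QED

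{\bf Proof of Theorem \ref{balls}:} Take $w$ as in Lemma \ref{escape}. For $u\in V_0$, pull back the family of abelian varieties on $X'$ along $f\circ j_u$, with $j_u$ as in \eqref{curve}. We get a polarized abelian scheme over some $Y(N)$, with admissible monodromy. Its local monodromy $T$ is a non-zero power of $\rho(\gamma_w)$, and $(T-1)^2=0$. By admissibility $\rho(\gamma_w)$ is unipotent, and $T-1$ is a non-zero multiple of $\log\rho(\gamma_w)\neq0$. The image of $T-1$ in $V'$ is thus independent of $u$. It is a totally isotropic $K'$-subspace, since $T$ is unitary and $(T-1)^2=0$. Hence it is a line $K'w'$.

By Proposition \ref{cusp}(i) and \eqref{norm}, the quotient $(h_{w'}\circ F)/h_w$ is constant on $\HH_u$ for every $u\in V_0$. Since $V_0$ is dense in $V_0\otimes_K\C$, this quotient does not depend on $\tau$ for any $u$. Write $F=(u',\tau')$ in the coordinates attached to $w'$. By \eqref{horo}, there is a positive function $a(u)$ such that
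\begin{equation}\label{main}
\im\tau'-|u'|^2=a(u)\,(\im\tau-|u|^2).
\end{equation}
Applying $\partial^2/\partial\tau\partial\bar\tau$ gives $\partial u'/\partial\tau=0$. Applying $\partial/\partial\tau$ then gives $\partial\tau'/\partial\tau=a(u)$. So $a(u)$ is both holomorphic and real, and it is a constant $a$.

It now follows from \eqref{main} that $|u'|^2-a|u|^2$ is pluriharmonic. In orthonormal coordinates $u_j$, this gives $|\partial u'/\partial u_j|^2=a$. Applying $\partial^2/\partial u_l\partial\bar u_l$, we find that $|\partial^2u'/\partial u_j\partial u_l|^2=0$. Hence $u'$ is an affine function of $u$. The pluriharmonic function $|u'|^2-a|u|^2$ then has no quadratic part, and \eqref{main} shows that $\tau'$ is affine too.

Thus $F$ is induced by a linear map $\Phi:V_\C\to V'_\C$, and \eqref{main} says that $(\Phi x,\Phi x)=a\,(x,x)$. So $a^{-1/2}\Phi$ is an isometric embedding of hermitian spaces, and $F$ is a totally geodesic isometric embedding. \QED

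\begin{corollary}
Let $X$ and $X'$ be as in Theorem \ref{balls}. Every proper holomorphic map $X\to X'$, and in particular every closed holomorphic embedding, is totally geodesic. If $\dim X>\dim X'$, there is no holomorphic map $X\to X'$ with dense image.
\end{corollary}

{\bf Proof:} Neither $X$ nor $X'$ is compact. So in both cases the image would not be relatively compact, and Theorem \ref{balls} applies. \QED

\begin{remark}
Theorem \ref{balls} also gives information when the target has no level structure. Suppose that $\Gamma'$ is torsion-free and preserves a lattice $L'$, and that $f:X\to X'$ is proper and not totally geodesic. Then $\rho^{-1}(\Gamma_{L'}(6))$ is a non-congruence subgroup of finite index in $\Gamma$.
\end{remark}

\section{Non-rigid examples}\label{sec5}

The first example shows that one prime is not enough in the definition of admissibility.

\begin{example}\label{ex1}
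The curve $Y(4)$ is isomorphic to $\PP^1\smallsetminus\{0,\infty,\pm1,\pm i\}$. The function $t\mapsto t+i/t$ sends the pairs $\{0,\infty\}$, $\{1,i\}$ and $\{-1,-i\}$ to $\infty$, $1+i$ and $-1-i$. So it defines a finite map of degree two
\[
f:Y(4)\longrightarrow\PP^1\smallsetminus\{\infty,\pm(1+i)\}\cong\Gamma'\backslash\HH ,
\]
where $\Gamma'$ is a torsion-free subgroup of index two in $\Gamma(2)$. The closure of $\Gamma'$ in $\GL_2(\Z_2)$ is a pro-$2$ group, and $f$ is proper. But $f$ is ramified where $t^2=i$, so it is not an immersion. \hfill$\Box$
\end{example}

The next one shows that it is not enough for the source to be arithmetic.

\begin{example}
Pull back the finite \'etale cover $Y(6)\to\Gamma'\backslash\HH$ along the map $f$ of Example \ref{ex1}, and take a connected component. It is a finite \'etale cover of $Y(4)$, so it has the form $\Gamma\backslash\HH$ with $\Gamma$ of finite index in $\SL_2(\Z)$. Its projection to $Y(6)$ is proper and ramified, although $\Gamma(6)$ is admissible. By Theorem \ref{balls}, $\Gamma$ is not a congruence subgroup. \hfill$\Box$
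\end{example}

The same phenomenon occurs for Theorem \ref{schemes} in relative dimension two.

\begin{example}
The Jacobians of the curves $y^2=x^5-5x^3+5x-2t$ form an abelian scheme over $\PP^1\smallsetminus\{\pm1,\infty\}\cong\Gamma'\backslash\HH$. At $t=1$ the right hand side is $(x-2)(x^2+x-1)^2$, and the toric rank is $2$. At $t=\infty$ the curve has potentially good reduction, with limit $y^2=x^5-1$. So no finite cover of this family is isogenous to a product as in Theorem \ref{schemes}, although the monodromy becomes admissible once the $6$-torsion is trivialized. By Corollary \ref{noncong}, the kernel of the monodromy modulo $M$ is a non-congruence subgroup whenever $M>1$ is not a prime power. \hfill$\Box$
\end{example}

\section{Conclusion}

Every non-compact arithmetic ball quotient has an explicit finite cover, the one of level $6$, into which non-compact congruence quotients can be mapped properly only in a totally geodesic way. This answers both of Siu's problems for that class, with no restriction on the dimensions. It does not decide them for compact quotients, for non-congruence sources, or for targets whose level is a prime power.

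Our argument sees only the part of a family that degenerates, and this leaves the following question.

\emph{Is there an integer $M$ such that every abelian scheme with constant $M$-torsion over a complete modular curve $X(N)$ is constant?}

A positive answer would make the factor $B$ in Theorem \ref{schemes} constant for families of sufficiently divisible level.

\end{document}
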